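\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\T}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\cO}{\mathcal O}\newcommand{\cH}{\mathcal H}
\newcommand{\fp}{\mathfrak p}\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}\newcommand{\fm}{\mathfrak m}
\newcommand{\wt}{\widetilde}\newcommand{\wh}{\widehat}
\newcommand{\ad}{\mathrm{ad}}\newcommand{\scn}{\mathrm{sc}}
\newcommand{\Sha}{\mathrm{III}}\newcommand{\one}{\mathbf 1}
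\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title[Genuine algebraic modular forms (mod $p$)]{Hecke eigensystems of genuine algebraic modular forms (mod $p$) and the Shimura correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Algebraic modular forms, Hecke eigensystems, metaplectic groups, Shimura correspondence}

\begin{abstract}
Let $G$ be any definite inner form of a simply connected almost simple Chevalley group over a totally real field. We prove that every system of Hecke eigenvalues (mod $p$) on the metaplectic double cover of $G$ comes from an algebraic modular form on a linear group with the dual root system. There is no condition on the prime, the level or the eigensystem, and the correspondence extends to the completed $p$-adic Hecke algebras. We also prove a converse at Iwahori level.
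\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

A theorem of Serre \cite{Serre} places the Hecke eigensystems of all modular forms (mod $p$) on a definite quaternion algebra. Gross \cite{Gross} developed the theory of algebraic modular forms for general definite groups. Serre's theorem was then extended to Siegel modular forms by Ghitza \cite{Ghitza}, and to Shimura varieties of Hodge type by Terakado and Yu \cite{TY}. In these results the two groups are inner forms of one another, and they are compared by restricting forms to a finite subscheme.

Forms of half-integral weight live on double covers. Shimura \cite{Shimura} discovered that their eigensystems also belong to a linear group, and the same is expected for every cover (see \cite{GG}). This was proved for covers of $\mathrm{GL}_2$ by Flicker \cite{Flicker}, for covers of $\mathrm{GL}_n$ under local hypotheses by Flicker and Kazhdan \cite{FK}, and for the double cover of $\mathrm{Sp}_{2g}$ by Waldspurger \cite{W91} ($g=1$) and by Gan and Ichino \cite{GI}. Li \cite{Li2} stabilized the trace formula of the last group. For other root systems there are local correspondences, due to Savin \cite{Savin} and to Adams and Herb \cite{AH}.

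Here we establish the correspondence for all mod $p$ and $p$-adic eigensystems on the double covers of definite groups of types
\[A_1,\quad B_g,\quad C_g,\quad D_{2g},\quad E_7,\quad E_8,\quad F_4,\quad G_2 .\]
These are all the types whose split form has a compact inner form.

We need some notation. Let $F$ be a totally real field, $p$ any prime, and $\fp$ a place above $p$. Let $G$ be an inner form of a split, simply connected, almost simple $F$-group, with $G(F\otimes\R)$ compact. Let $\wt G(\A)$ be its metaplectic double cover (\S\ref{covers}). Let $H$ be a simply connected $F$-group with the dual root system, which is compact at infinity and split at every finite place other than $\fp$. Thus $H$ has the type of $G$, except that $B_g$ and $C_g$ are interchanged.

For a large finite set $S$ of places, the unramified Hecke algebra $\cH^S$ of $H$ acts on genuine forms on $\wt G$ (\S\ref{linear}). For levels $U^p$ and $U_H^p$ away from $p$, we write $\T(\wt G,U^p)$ and $\T(H,U_H^p)$ for its completions on the forms of all $p$-power levels (\S\ref{forms}).

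\begin{thm}\label{main}
{\rm (1)} For every level $U^p$ there are a finite set $S$ and a level $U_H^p$, hyperspecial outside $S$, such that the identity of $\cH^S$ extends to a continuous surjection
\[\T(H,U_H^p)\longrightarrow \T(\wt G,U^p).\]
In particular, every system of Hecke eigenvalues appearing in genuine algebraic modular forms {\rm (mod $p$)} on $\wt G$ appears in algebraic modular forms {\rm (mod $p$)} on $H$.

{\rm (2)} Assume that $\fp$ is the only place above $p$, and that $G$ is split at all other finite places. Let $U_H^p$ be a product of Iwahori and hyperspecial subgroups. Then every system of Hecke eigenvalues {\rm (mod $p$)} on $H$ of tame level $U_H^p$ appears on $\wt G$, after finitely many places are discarded.
\end{thm}

We deduce (1) from a statement in characteristic zero. In \S\ref{cusp} we attach to an \emph{elliptic pair} $(L,X)$ in the Lie algebra of $G(F_\fp)$ a sequence of characters $\psi_{X,m}$ of small compact open subgroups.

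\begin{thm}\label{classical}
Let $(L,X)$ be an elliptic pair and let $m\ge m_0(L,X)$. Let $\wt\pi$ be a genuine automorphic representation of $\wt G(\A)$ such that $\wt\pi_\fp$ contains $\psi_{X,m}$. Then some automorphic representation $\pi$ of $H(\A)$ has the same infinitesimal character as $\wt\pi$ and, outside a finite set $S$, the same Hecke eigenvalues. The set $S$ and the level of $\pi$ away from $p$ can be chosen to depend only on the level of $\wt\pi$ away from $p$.
\end{thm}

We do not treat outer forms or covers of higher degree, and we cannot remove the hypothesis at $\fp$ from Theorem \ref{classical}. As $H$ is simply connected, Satake parameters are compared in the adjoint quotient of the dual group of $\wt G$. For $E_8$, $F_4$ and $G_2$ this loses nothing.

The argument runs as follows. In \S\ref{stable} we define stable conjugacy on $\wt G$. It depends on a square root in a dual torus, and we normalize it by lifting Steinberg's cross-section. For symplectic groups a related calibration was introduced by Li \cite{Li1}.

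In \S\ref{transfer} we prove the local identities that are needed, by descent to the theorems of Ng\^o and Waldspurger on Lie algebras. The idea of reducing metaplectic orbital integrals to endoscopic ones goes back to \cite{FK}; endoscopy for Lie algebras is also applied to covers by Le and Zhao \cite{LZ}.

In \S\ref{trace} we compare the trace formulas. An element may have the required square root at every place without having one over $F$. We show that such elements cancel, through a Brauer--Manin pairing. The compactness of $G(F\otimes\R)$ is essential in this step.

In \S\ref{eigen} we separate eigensystems by contracting Hecke operators, in the manner of Labesse \cite{Labesse}. We then remove the hypothesis at $\fp$ by congruences, following Emerton--Pa\v sk\=unas \cite{EP} and Fintzen--Shin \cite{FS}.

Combined with \cite{TY}, Theorem \ref{main} shows that the eigensystems (mod $p$) on the double cover of a definite group $\mathrm{Spin}(2g+1)$ are those of Siegel modular forms of genus $g$ (Corollary \ref{siegel}).

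\section{Algebraic modular forms on double covers}

Let $G^*$ be the split form of $G$, with split maximal torus $T_0$, Weyl group $W$ and simple roots $\alpha_i$. Let $Q$ be the $W$-invariant quadratic form on $Y=X_*(T_0)$ with value $1$ on the short coroots. Its bilinear form $B$ satisfies
\begin{equation}\label{B}
B(\alpha^\vee,y)=Q(\alpha^\vee)\,\alpha(y).
\end{equation}
All base fields have characteristic zero. For a torus $A$ over a field $k$, let $\wh A$ be the $k$-torus with $X_*(\wh A)=X^*(A)$. If $T$ is a maximal torus of $G$, then $B$ is integral on $X_*(T_\ad)\times X_*(T)$. So any homomorphism $A\to T_\ad$ gives a homomorphism
\[b=b_A:T\longrightarrow\wh A.\]

\subsection{The covers}\label{covers}
We use the following results of Brylinski and Deligne \cite[\S\S2--4, 10]{BD} on central extensions of Zariski sheaves by $K_2$.
\begin{itemize}
\item[(a)] Each inner form $G$ of $G^*$ has a unique extension $E$ with invariant $Q$. Isomorphisms between inner forms lift uniquely. A simply connected group has no nontrivial homomorphism to $K_2$.
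\item[(b)] Extensions of a torus $T$ satisfy Galois descent. The automorphism group of such an extension is $\Hom(T,K_2)=\wh T(k)$. For split $T$, the element $\chi\otimes c$ acts by $t\mapsto\{c,\chi(t)\}$.
\item[(c)] For a maximal torus $T\subset G$, the action of $T_\ad$ on $E|_T$ is given, up to a sign convention, by the map $T_\ad\to\wh T$ defined by $B$.
\end{itemize}
For a local field $k$, the push-out of $E(k)$ by the quadratic Hilbert symbol is a double cover $\wt G(k)$. These covers assemble into $\wt G(\A)$, and $E(F)\to\wt G(\A)$ factors through $G(F)$. At a real place of $F$ the cover splits uniquely, since $G(F_v)$ is connected and simply connected. A function is \emph{genuine} if it changes sign under the central element $-1$.

Let $k$ be $\ell$-adic, with integers $\cO$ and uniformizer $\varpi$. For $\ell$ odd, $\wt G^*(k)$ has a standard splitting $\sigma$ over $G^*(\cO)$, compatible with the canonical lifts $x_\alpha$ of the root subgroups. For any $\ell$, and $X\in\fg(k)$ with small invariants, let $e(X)$ be the square of either lift of $\exp(X/2)$. The map $e$ is continuous and equivariant. It defines a splitting, again written $\sigma$, over each sufficiently small compact open subgroup.

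\subsection{The linear group and Hecke operators}\label{linear}
Put $n_\alpha=2$ if $Q(\alpha^\vee)$ is odd, and $n_\alpha=1$ otherwise. Then $n_\alpha Q(\alpha^\vee)\in\{2,6\}$. Let $H^*$ be the split simply connected group with coroots $\alpha'^\vee=n_\alpha\alpha^\vee$ and roots $\alpha'=\alpha/n_\alpha$. The inclusion of its coroot lattice $Y'$ in $Y$ defines a $W$-equivariant isogeny
\[\iota:T_0'\longrightarrow T_0,\]
whose kernel is killed by $2$. The group $H$ is an inner form of $H^*$; it exists by \cite[Prop.~2.6]{K86}.

Each maximal torus $T$ of $G$ is a twist of $T_0$ by $W$, so it has an isogeny $\iota:T'\to T$. By \eqref{B} the form $B$ is even on $X_*(T_\ad)\times X_*(T')$. Hence $B/2$ defines
\[b'=b'_A:T'\longrightarrow\wh A,\qquad b'(\delta)^2=b(\iota\delta).\]

Let $w_i(t)=x_{\alpha_i}(t)x_{-\alpha_i}(-t^{-1})x_{\alpha_i}(t)$ and $h_i(t)=w_i(t)w_i(-1)$. By the Steinberg relations,
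\[s\Bigl(\prod_i\alpha_i'^\vee(t_i)\Bigr)=\prod_i h_i\bigl(t_i^{n_{\alpha_i}}\bigr)\]
is a $W$-equivariant homomorphism from $T_0'(k)$ to the center of $\wt T_0(k)$, lifting $\iota$.

Suppose that $\ell$ is odd. Through $s$ and the Satake isomorphism for covers \cite{McN}, the ring $\Z[1/\ell][Y']^W$ becomes a subring of the genuine spherical Hecke algebra. Integrality holds because the Satake transform is triangular, with powers of $\ell$ on the diagonal. The same ring is the spherical Hecke algebra of $H^*(k)$. We put $\cH^S=\bigotimes_{v\notin S}\Z_p[Y']^W$.

\subsection{Algebraic modular forms}\label{forms}
A \emph{level} for $\wt G$ is a compact open subgroup $U=\prod U_v$ of $G(\A_f)$ with a splitting, which is the standard one at almost all places. For a ring $R$, let $M(\wt G,U,R)$ be the module of genuine functions
\[G(F)\backslash\wt G(\A_f)/U\longrightarrow R.\]
We define $\T(\wt G,U^p)$ as the completion of $\cH^S$ with respect to the annihilators of the modules $M(\wt G,U_pU^p,\Z/p^N)$, for all $U_p$ and $N$. The definitions for $H$ are analogous. We fix an isomorphism $\overline\Q_p\cong\C$.

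A lattice in an algebraic representation becomes trivial modulo $p^N$ on a small $U_p$. So the action of $\cH^S$ on forms of any weight extends continuously to $\T$. An eigensystem (mod $p$) of tame level $U^p$, in any weight, appears in trivial weight for every open pro-$p$ group $U_p$. In particular there are finitely many such systems.

\section{Stable conjugacy on the cover}\label{stable}

We explain how to carry a lift of a regular semisimple element to its stable conjugates, and then choose a preferred lift.

\subsection{Transport of lifts}
Let $G_1,G_2$ be inner forms of $G^*$ over $k$. Let $\gamma_i\in G_i(k)$ be regular semisimple elements with the same image in $T_0/W$. Their centralizers are canonically isomorphic tori; call them $T$. The inner isomorphisms taking $\gamma_1$ to $\gamma_2$ form a $T_\ad$-torsor. Suppose that it is induced from a torsor $P$ under a torus $A\to T_\ad$.

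By (b), we may twist the trivial extension $K_2\times\wh A$ by $P$. This gives a commutative extension $D_P$ of $\wh A$. By (a), (c) and descent there is a canonical isomorphism
\begin{equation}\label{baer}
E_2|_T\cong E_1|_T+b_A^*D_P,
\end{equation}
where $+$ is the Baer sum.

Let $\tilde t\in E_1(k)$ lie over $t\in T(k)$, and let $y\in\wh A(k)$ satisfy $y^2=b(t)$. Choose a lift $\tilde y\in D_P(k)$. We write $\tau(\tilde t,y)\in E_2(k)$ for the element corresponding to $(\tilde t,\tilde y^2)$ under \eqref{baer}. It is well defined modulo $2K_2(k)$. So for local $k$ the map $\tau$ is defined on the double covers. The construction has the following properties.
\begin{itemize}
\item[(T1)] $\tau$ is multiplicative in $(\tilde t,y)$ and is the identity on $K_2(k)/2$. In particular it takes $(\tilde t^{\,2},y^2)$ to the square of a lift of $t$.
\item[(T2)] $\tau$ is functorial in $(A,P)$ and is transitive. If $P$ has a $k$-point, then $\tau$ is the lift of the corresponding isomorphism.
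\item[(T3)] $\tau$ commutes with extension of $k$. So for data defined over $F$, it takes the rational lift of $\gamma_1$ in $\wt G_1(\A)$ to that of $\gamma_2$.
\end{itemize}

Now let $k$ be nonarchimedean. An element $\kappa\in\wh A(k)[2]$ is a Galois invariant character $X_*(A)\to\{\pm1\}$. We write $\langle\kappa,P\rangle$ for its Tate--Nakayama pairing with $P\in H^1(k,A)$.

\begin{lemma}\label{sign}
{\rm (1)} For $\kappa\in\wh A(k)[2]$ one has $\tau(1,\kappa)=\langle\kappa,P\rangle$.

{\rm (2)} Let $G_1=G_2$, and let $M\supset T$ be a connected reductive subgroup in which $\gamma_1,\gamma_2$ are stably conjugate. Let $A$ be the preimage of $T$ in $M_\scn$, and $P\subset M_\scn$ the transporter. If $\tilde z$ lies over a central element $z$ of $M(k)$, then $\tau(\tilde z,\kappa)=\langle\kappa,P\rangle\,\tilde z$.
\end{lemma}
\begin{proof}
(1) We must show that $\tilde\kappa^2\in K_2(k)$ has Hilbert symbol $\langle\kappa,P\rangle$. This assertion makes sense for any torus $A$, and both sides are functorial.

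Choose a finite Galois extension $k'/k$ which splits $A$ and contains a quadratic extension $k_2=k(\sqrt d)$. By Tate--Nakayama duality, $P$ is represented by a cocharacter of norm zero. Hence $P$ is induced along a homomorphism $(\Res_{k'/k}\Gm)/\Gm\to A$. So we may assume that $\wh A$ is the norm one torus of $k'$. Then $\kappa=\pm1$ lies in the norm one torus of $k_2$, and we may assume that $k'=k_2$ and $\kappa=-1$.

Put $R=\Res_{k_2/k}\Gm$. Identify $A$ with the kernel of the norm on $R$, and $\wh A$ with $R/\Gm$. Then $P$ is the fiber of the norm over some $c\in k^\times$. The inclusion $P\subset R$ splits the pull-back of $D_P$ to $R$. The restriction of this splitting to $\Gm$ is $x\mapsto\{c,x\}^{\pm1}$; by (b) this can be checked over $\bar k$. Since $\sqrt d\in R(k)$ maps to $\kappa$, we get $\tilde\kappa^2=\{c,d\}^{\pm1}$. Its Hilbert symbol is $-1$ exactly when $P$ is nontrivial.

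(2) By \eqref{B} we have $b(z)=1$. In view of (1) and (T1), it suffices to show that \eqref{baer} is the identity on the fiber over $z$. Since $k$ is algebraically closed in $k(P)$, the map $K_2(k)\to K_2(k(P))$ is injective \cite[Thm.~3.6]{Suslin}. Over $k(P)$ the isomorphism \eqref{baer} is conjugation by a point of $M_\scn$. It fixes $\tilde z$, because the commutator with $\tilde z$ is a homomorphism $M_\scn\to K_2$.
\end{proof}

\subsection{The cross-section and matching functions}
Consider the morphism
\[\wt\Sigma(c)=\prod_i x_{\alpha_i}(c_i)\,w_i(-1)\]
from affine space to the extension of $G^*$, and its projection $\Sigma(c)\in G^*$. By \cite[Thm.~1.4]{Steinberg}, in every characteristic the elements $\Sigma(c)$ are regular and form a section of $G^*\to T_0/W$.

Let $\delta\in H^*(k)$ be semisimple, and suppose that the class $\iota\delta$ is regular. We then call $\delta$ \emph{$G$-regular}. Let $\Sigma(c)$ represent $\iota\delta$. For $\gamma\in G(k)$ in the same class, we transport from $\Sigma(c)$ to $\gamma$ with $A=T_\ad$, and put
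\[\Lambda_\delta(\gamma)=\tau\bigl(\wt\Sigma(c),b'(\delta)\bigr).\]
This lift depends only on $\gamma$ and the stable class of $\delta$, and it is equivariant in $\gamma$. If $\delta$ and $\gamma$ are defined over $F$, it is the rational lift, by (T3).

Let $k$ be local. For a regular semisimple class in a reductive group or Lie algebra, let $\cl(\cdot)$ be its set of $k$-points. We give each orbit in it the measure $|D|^{1/2}dg/dt$, where $D$ is the Weyl discriminant. Measures on isogenous tori are chosen to agree on Lie algebras. At good places, hyperspecial subgroups have volume one; this is compatible with central isogenies of degree prime to $\ell$. Put
\[\Phi(\delta,\tilde f)=\int_{\cl_G(\iota\delta)}\tilde f(\Lambda_\delta(\gamma)),\qquad
SO(\delta,f)=\int_{\cl_H(\delta)}f.\]

\begin{defn}
A genuine test function $\tilde f$ on $\wt G(k)$ and a test function $f$ on $H(k)$ \emph{match} if $\Phi(\delta,\tilde f)=SO(\delta,f)$ for all $G$-regular $\delta\in H^*(k)$.
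\end{defn}

\section{Transfer of orbital integrals}\label{transfer}

This section provides matching functions at every place. Except in \S\ref{real}, the field $k$ is $\ell$-adic.

\subsection{Endoscopy for Lie algebras}
Let $M$ be reductive and $X\in\fm(k)$ regular semisimple, with centralizer $T$. Let $\kappa$ be a Galois invariant character of the coroot lattice. The integral $O^\kappa_X$ is taken over $X_1\in\cl(X)$, with weight $\langle\kappa,\mathrm{inv}(X,X_1)\rangle$. Let $M_\kappa$ be the quasi-split group with maximal torus $T$ and roots $\{\alpha:\kappa(\alpha^\vee)=1\}$.

Two quasi-split groups are \emph{related} if there is a Galois equivariant isomorphism of their rational cocharacter spaces under which simple roots and simple coroots correspond up to positive scalars. A test function is \emph{stable cuspidal} if its regular orbital integrals vanish off the elliptic set and are constant on stable classes. We use the following theorems.

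\begin{itemize}
\item[(E1)] Let $M$ be reductive over $\cO$, with $\ell$ large, and let $X\in\fm(\cO)$ be topologically nilpotent. If $M_\kappa$ is ramified, then $O^\kappa_X(\one_{\fm(\cO)})=0$ \cite[Prop.~7.5]{K86}. If $M_\kappa$ is unramified and $X$ is $M_\ad(\cO)$-conjugate to a point of the Kostant section, then $O^\kappa_X(\one_{\fm(\cO)})=SO(X,\one_{\fm_\kappa(\cO)})$ \cite[Thm.~1]{Ngo}, \cite{W06}.
\item[(E2)] Every test function on $\fg(k)$ has a transfer to the Lie algebra of each endoscopic group of $G_\ad$, and transfer commutes with the Fourier transform up to a constant \cite{W97,Ngo}. One may take $\langle\kappa,\mathrm{inv}(X^*,X)\rangle$ as the transfer factor, where $X^*\in\fg^*(k)$ is the representative in the Kostant section \cite[Thm.~5.1]{K99}.
\item[(E3)] For related groups, every test function on one Lie algebra has the same stable orbital integrals as some test function on the other \cite[\S1.8]{W08}. If the groups are unramified and $\ell$ is large, this holds for the characteristic functions of the integral points \cite[Thm.~2]{Ngo}, \cite{W08}.
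\item[(E4)] The stable orbital integrals of stable cuspidal functions on a group are exactly those stable orbital integrals on its quasi-split form which vanish off the elliptic set \cite[Prop.~3.5]{Arthur}, \cite[I.4.12]{MW}.
\end{itemize}

\subsection{The unit element}
Assume that $G$ and $H$ are split over $k$, that $k/\Q_\ell$ is unramified, and that $\ell$ is large. Put $K=G(\cO)$. Let $\tilde\one_K$ be the genuine function supported over $K$ and equal to $1$ on $\sigma(K)$.

\begin{prop}\label{unit}
{\rm (1)} The functions $\tilde\one_K$ and $\one_{H(\cO)}$ match.

{\rm (2)} Let $\gamma\in G(k)$ be regular semisimple with centralizer $T$, and let $y\in\wh T(k)$. Suppose that $(\gamma,y)=(\iota\delta,b'\delta)$ with $\delta\in T'(\bar k)$. If
\begin{equation}\label{int}
\int_{\cl(\gamma)}\tilde\one_K\bigl(\tau(\tilde\gamma,y)\bigr)
\end{equation}
is nonzero, then $\delta$ is defined over an unramified extension. Here $\tau$ is formed with $A=T$ and the transporter in $G$.
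\end{prop}
\begin{proof}
We first compute \eqref{int}. By transitivity we may assume that $\gamma\in K$ and $\tilde\gamma=\sigma(\gamma)$. Write the topological Jordan decompositions
\[\gamma=zu,\qquad y=y_sy_u,\qquad \delta=\delta_s\delta_u .\]
The element $\delta_u$ is rational, since $\iota$ has degree prime to $\ell$. The centralizer $M$ of $z$ is connected reductive over $\cO$, and every stable conjugate of $z$ in $K$ is $K$-conjugate to $z$ \cite[Prop.~7.1]{K86}. So \eqref{int} equals the corresponding integral over the elements $zu_1\in M(\cO)$ in the stable class of $\gamma$ in $M$.

Let $A$ and $P$ be as in Lemma \ref{sign}(2), and let $\kappa\in\wh A(k)[2]$ be the image of $y_s$. The pair $(u,y_u)$ is the square of a topologically unipotent pair. By (T1) and Lemma \ref{sign},
\[\tau(\sigma(\gamma),y)=\langle\kappa,P\rangle\,\sigma(zu_1).\]
Hence \eqref{int} equals $O_X^\kappa(\one_{\fm(\cO)})$, where $X=\log u$. For a root $\alpha$ of $M$ we have $\alpha'(\delta_s)^{n_\alpha}=\alpha(z)=1$. Therefore
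\begin{equation}\label{kappa}
\kappa(\alpha^\vee)=\alpha'(\delta_s)^{n_\alpha Q(\alpha^\vee)/2}=\alpha'(\delta_s).
\end{equation}
Thus the roots of $M_\kappa$ are the $\alpha$ with $\alpha'(\delta_s)=1$.

(2) By (E1) the group $M_\kappa$ is unramified. So inertia acts on $X_*(T')$ through the Weyl group of $M_\kappa$, which fixes $\delta_s$. As $\delta_s$ has order prime to $\ell$, inertia fixes $\delta_s$, and hence $\delta$.

(1) Both integrals vanish unless $\delta$ is compact. In that case we may take $\delta\in H(\cO)$ and $\gamma=\Sigma(c)$ with $c$ integral. Then $\wt\Sigma(c)=\sigma(\gamma)$, so $\Phi(\delta,\tilde\one_K)$ is \eqref{int}.

Since $\gamma$ has regular reduction, the reduction of $X$ is regular nilpotent in $\fm$. Its centralizer in $M_\ad$ is smooth and connected. By the theorems of Lang and Hensel, $X$ is $M_\ad(\cO)$-conjugate to its Kostant representative.

The centralizer $H_{\delta_s}$ is unramified, and by \eqref{kappa} it is related to $M_\kappa$. So (E1) and (E3) identify \eqref{int} with the stable orbital integral at $\log\delta_u$ of the integral points of $\fh_{\delta_s}$. By the same descent on $H$, this is $SO(\delta,\one_{H(\cO)})$.
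\end{proof}

\subsection{Functions supported near the identity}\label{cusp}
In this subsection ``near'' refers to the images in $T_0/W$ or $T_0'/W$. Let $\tilde f$ be supported near $1$, and put $\varphi=\tilde f\circ e$.

If $\iota\delta$ is near $1$, then $\delta=a\exp X'$ uniquely, with $a\in(\ker\iota)(k)$ and $X'$ near $0$. The element $\Sigma(c)$ is close to a fixed regular unipotent element. This has two consequences. First, $X^*=\log\Sigma(c)$ is $G^*_\ad(k)$-conjugate to its Kostant representative, because the Kostant section is transverse to the orbits. Second, $\wt\Sigma(c)=\pm e(X^*)$ with a constant sign, by continuity. Now (T1) and Lemma \ref{sign}(1) give
\begin{equation}\label{germ}
\Phi(a\exp X',\tilde f)=\pm\int_{X\in\cl_{\fg}(X^*)}\langle b'(a),\mathrm{inv}(X^*,X)\rangle\,\varphi(X),
\end{equation}
where $\mathrm{inv}(X^*,X)\in H^1(k,T_\ad)$.

\begin{prop}\label{small}
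If $H$ is split over $k$, then every $\tilde f$ supported sufficiently near $1$ has a matching function.
\end{prop}
\begin{proof}
Each $a$ is stably conjugate to one of the finitely many points $a_0\in T_0'(k)$ of $\ker\iota$. The centralizer $H_{a_0}$ is connected and split. As in \eqref{kappa}, it is related to the split endoscopic group of $G_\ad$ defined by $b'(a_0)$. By (E2) and (E3), the function \eqref{germ} of $X'$ is a stable orbital integral on $\fh_{a_0}(k)$. It is supported near $0$.

By Harish-Chandra descent, there is a test function on $H(k)$, supported near $a_0$, with these stable orbital integrals. We take the sum over the classes of $a_0$.
\end{proof}

We say that $\tilde f$ and $f$ form a \emph{cuspidal pair} if both are supported near $1$, if $\tilde f\circ e$ and $f\circ\exp$ are stable cuspidal, and if $\Phi(\delta,\tilde f)=SO(\delta,f)$ for $\delta$ near $1$. Here $H$ need not be split. By \eqref{germ} with $a=1$, (E3) and (E4), a stable cuspidal function supported near $1$ on either group belongs to a cuspidal pair.

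Fix a nontrivial additive character $\psi$ of $k$. Let $L\subset\fg(k)$ be a lattice, with dual $L^\vee$ for $\psi$ and the Killing form. We call $(L,X)$ an \emph{elliptic pair} if $X+L^\vee$ consists of regular elliptic elements. For large $m$, the set $K_m=\exp(p^mL)$ is a group, and
\[\psi_{X,m}(\exp p^mZ)=\psi\bigl((X,Z)\bigr)\]
is a character of it of $p$-power order. Here $k=F_\fp$, and we lift $K_m$ by $\sigma$. The same definitions apply to $H$.

\begin{lemma}\label{positive}
Let $(L,X)$ be an elliptic pair for $G$. For $m\ge m_0(L,X)$ there is a cuspidal pair such that $\tr\wt\pi(\tilde f)\ge0$ for all irreducible genuine $\wt\pi$, with strict inequality if $\wt\pi$ contains $\psi_{X,m}$. The same holds with the roles of $\wt G$ and $H$ exchanged.
\end{lemma}
\begin{proof}
Choose a nonnegative test function supported in the stable classes of $X+L^\vee$, whose support meets every rational class in them. Divide it by its orbital integrals, and rescale. This gives a stable cuspidal function $\phi$, and we can arrange that $\phi\ge\one_{X+L^\vee}$.

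Write $\phi$ as $\one_{X+L^\vee}$ plus a nonnegative combination of characteristic functions of lattice cosets. Its Fourier transform $\hat\phi$ is stable cuspidal, by (E2) and the compatibility of the Fourier transform with constant terms. So is $Z\mapsto\hat\phi(-p^{-m}Z)$.

For large $m$, the corresponding genuine function is a nonnegative combination of idempotents attached to characters of small compact open subgroups. The idempotent of $\psi_{X,m}$ occurs with positive coefficient.
\end{proof}

\subsection{Contracting functions}
Assume that $G$ and $H$ are split over $k$. Let $J$ be a small principal congruence subgroup of $G(\cO)$ or, if $\ell$ is odd, the standard Iwahori subgroup. Put $J_T=J\cap T_0(k)$. Choose a compact open subgroup $J'\subset H(k)$ with an Iwahori factorization and with $J'\cap T_0'(k)=\iota^{-1}(J_T)$. If $J$ is the Iwahori subgroup, we take the Iwahori subgroup for $J'$. In both cases $s=\sigma\circ\iota$ on $\iota^{-1}(J_T)$.

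For strictly dominant $\mu\in Y'$, put $t_\mu=\mu(\varpi^{-1})\in T_0'(k)$. Let $\tilde f_\mu$ and $f_\mu$ be the functions attached to the double cosets $\sigma(J)s(t_\mu)\sigma(J)$ and $J't_\mu J'$. We divide each by the square root of the number of single cosets that it contains.

We recall the standard calculations of \cite{Casselman}. They apply to the cover because $s(t_\mu)$ is central in $\wt T_0(k)$. Every element of $\sigma(J)s(t_\mu)\sigma(J)$ is $\sigma(J)$-conjugate to an element of $s(t_\mu)\sigma(J_T)$, and there the orbital integral is a positive constant independent of $\mu$. Up to such a constant,
\begin{equation}\label{jacquet}
\tr\wt\pi(\tilde f_\mu)=\sum_\chi\chi(\mu),
\end{equation}
where $\chi$ runs, with multiplicity, over the characters of $Y'$ on the $J_T$-invariants of the normalized Jacquet module. The same holds for $f_\mu$.

\begin{prop}\label{contract}
If $\mu$ is far from the walls, then $\tilde f_\mu$ matches $f_\mu$, up to a positive constant independent of $\mu$.
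\end{prop}
\begin{proof}
It suffices to prove that $\Lambda_\delta(\iota\delta)=s(\delta)$ for $\delta\in T_0'(k)$ with all $|\alpha_i'(\delta)|$ large. The Steinberg relations give
\[x_{\alpha_i}(c_i)w_i(-1)=x_{-\alpha_i}(c_i^{-1})\,h_i(c_i)\,x_{\alpha_i}(-c_i^{-1}),\]
and $x_{\alpha_i}$ commutes with $x_{-\alpha_j}$ for $i\ne j$. Put $\tilde h=\prod h_i(c_i)$, with image $h\in T_0(k)$. Then
\[\wt\Sigma(c)=\prod_i x_{-\alpha_i}(u_i)\cdot\tilde h\cdot\prod_i x_{\alpha_i}(u_i'),\qquad u_iu_i'=-\alpha_i(h)^{-1}.\]

It follows that the $i$-th fundamental character of $\Sigma(c)$ is $c_i$ times an integral polynomial in the $\alpha_j(h)^{-1}$, with constant term $1$. The fundamental characters of $h$ itself have the same shape. By Hensel's lemma, the point $c$ representing $\iota\delta$ has $h\cdot\iota(\delta)^{-1}$ close to $1$. So $\tilde h\,s(\delta)^{-1}$ is close to $1$.

Conjugation by $T_{0,\ad}(k)$ fixes $s(\delta)$, since $b(\iota\delta)$ is a square. After such a conjugation, all $u_i$ and $u_i'$ are small. Then $\wt\Sigma(c)$ lies in $\sigma(J_1)s(\delta)\sigma(J_1)$ for a small principal congruence subgroup $J_1$. It is therefore conjugate to $s(\delta)\sigma(t)$ with $t\in J_1\cap T_0(k)$. Comparing classes gives $t=1$, and (T2) finishes the proof.
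\end{proof}

We absorb the constant into $f_\mu$, and call $(\tilde f_\mu,f_\mu)$ a \emph{contracting pair} of level $J$.

\subsection{Real places}\label{real}
Let $G(\R)$ and $H(\R)$ be compact, with maximal tori $T$ and $T'$. Identify $\wt G(\R)$ with $G(\R)\times\{\pm1\}$. For a dominant weight $\lambda$ of $G$, define $\lambda'$ by $\lambda'+\rho'=\iota^*(\lambda+\rho)$.

\begin{prop}\label{arch}
The character $\Theta_\lambda$ matches a nonzero multiple of $\Theta_{\lambda'}$.
\end{prop}
\begin{proof}
The two Weyl numerators agree under $\iota$. The quotient of the Weyl denominators is the real valued function
\[q(\delta)=\prod_{\alpha>0,\ n_\alpha=2}\bigl(\alpha'(\delta)^{1/2}+\alpha'(\delta)^{-1/2}\bigr).\]
Write $\Lambda_\delta(\iota\delta)=(\iota\delta,\epsilon(\delta))$. It suffices to prove that $\epsilon=\pm\,\mathrm{sgn}\,q$.

The function $\epsilon$ is $W$-invariant. It is locally constant on the $G$-regular set, by (T1) and the fact that every element of $T'(\R)$ is a square. So we need only find its jumps at a generic point $\delta_0$ of a wall. If $\alpha'(\delta_0)=1$, the reflection $r_\alpha$ fixes $\delta_0$ and exchanges the two sides, and there is no jump.

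Suppose that $n_\alpha=2$ and $\alpha'(\delta_0)=-1$. Put $\delta=\delta_0\exp X'$ and $a=\alpha'^\vee(-1)$. The point $\delta_0\exp(r_\alpha X')$ on the other side equals $r_\alpha(a\delta)$. So the jump is $\epsilon(a\delta)/\epsilon(\delta)=\tau(1,b'(a))$, the transport being from $G^*$ to $G$.

As $\delta\to\delta_0$, the element $\Sigma(c)$ tends to a real regular element with nontrivial unipotent part. Hence the subgroup of $G^*(\R)$ attached to the root $\alpha$ of the centralizer of $\Sigma(c)$ is $\mathrm{SL}_2(\R)$. As $Q(\alpha^\vee)$ is odd, the cover is nontrivial on it, and the lifts of $\alpha^\vee(-1)$ have square $-1$. In $\wt G(\R)$ they have square $1$.

Finally, $a$ is the square of $a_1=\alpha'^\vee(\sqrt{-1})\in T'(\R)$, and $\iota a_1=\alpha^\vee(-1)$. By (T1) we get $\tau(1,b'(a))=-1$. Thus $\epsilon$ changes sign exactly where $q$ does.
\end{proof}

\section{Comparison of trace formulas}\label{trace}

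We return to the field $F$, and use Tamagawa measures. Let $\wt R$ and $R$ be the representations on genuine automorphic forms on $\wt G(\A)$ and on automorphic forms on $H(\A)$. If $\tilde f$ has regular semisimple support at one place, then
\[\tr\wt R(\tilde f)=\sum_\gamma I(\gamma),\qquad I(\gamma)=\int_{T_\gamma(F)\backslash G(\A)}\tilde f(g^{-1}\gamma g)\,dg,\]
where $\gamma$ runs over the regular semisimple conjugacy classes of $G(F)$.

\subsection{Cancellation in a stable class}

\begin{lemma}\label{cancel}
Let $\gamma\in G(F)$ be regular semisimple with centralizer $T$. If $x=b(\gamma)$ is not a square in $\wh T(F)$, then the sum of $I(\gamma_1)$ over the stable class of $\gamma$ is zero.
\end{lemma}
\begin{proof}
Put $\mathsf X=X^*(T)$. For a variety $Z$, let $\Br_1(Z)$ be the kernel of $\Br Z\to\Br Z_{\bar F}$. Recall that $\Br_1(T)/\Br F=H^2(F,\mathsf X)$ \cite[\S6]{Sansuc}. The Galois symbol turns a section of $K_2$ on a smooth variety into a Brauer class of order at most two. Let $\partial$ denote the Kummer maps for squaring, so that $\partial x\in H^1(F,\mathsf X/2)$.

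The commutator of $E|_T$ gives a Brauer class on $T\times T$. We claim that it is $(t,t')\mapsto\partial t\cup\partial b(t')$. The two classes agree over $\bar F$ by (c), and both vanish on the two axes. Since $\Br_1(T\times T)/\Br F=H^2(F,\mathsf X)^2$, they are equal. So the class $c\in H^2(F,\mathsf X)$ of $t\mapsto[t,\gamma]$ is the Bockstein of $\partial x$. In particular it depends only on the stable class of $\gamma$.

Next we show that $c\ne0$. The torus $T$ is anisotropic at a real place $w$. So $H^1(F,\mathsf X)=H^0(F,\mathsf X\otimes\Q/\Z)$ injects into $H^1(F_w,\mathsf X)$. The latter group is killed by $2$, so it injects into $H^1(F_w,\mathsf X/2)$. Now $\partial x$ vanishes at $w$, since $\wh T(F_w)$ is connected. If $c$ were zero, then $\partial x$ would come from $H^1(F,\mathsf X)$, and would therefore be zero. This contradicts the hypothesis.

If $c$ is nonzero at some place $v$, then $t\mapsto[t,\gamma]$ is a nontrivial character of $T(F_v)$, by local duality. In that case every $I(\gamma_1)$ vanishes. So assume that $c\in\Sha^2(F,\mathsf X)$.

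By the Hasse principle for $G$, the rational classes $\gamma_1$ in the $G(\A)$-class of $\gamma$ correspond bijectively to their transporters $P\in\Sha^1(F,T)$. Choose lifts $\tilde\gamma,\tilde\gamma_1\in E(F)$. The section $g\mapsto g\tilde\gamma g^{-1}\tilde\gamma_1^{-1}$ of $K_2$ on $P$ defines a Brauer class $\beta$, and
\[\beta(gt)=\beta(g)+c(t).\]
So $\beta\in\Br_1(P)$ corresponds to $c$ under the canonical isomorphism of \cite[\S6]{Sansuc}.

Conjugation by $(g_v)\in P(\A)$ shows that $I(\gamma_1)=\pm I(\gamma)$, the sign being given by $\sum_v\mathrm{inv}_v\,\beta(g_v)$. This Brauer--Manin sum is the Poitou--Tate pairing of $c$ with $P$ \cite[\S8]{Sansuc}. That pairing is perfect and $c\neq0$, so the sum over $P$ vanishes. The same argument applies to each adelic class in the stable class.
\end{proof}

\subsection{The trace identity}\label{identity}
Let $S_0$ be a finite set of places containing those above $2$, $p$ and $\infty$, such that Proposition \ref{unit} applies outside $S_0$. Enlarge it so that the narrow class group of $\cO_{F,S_0}$ is trivial. By the Chebotarev theorem, there is a nonempty finite set $S_1$, disjoint from $S_0$, such that no quadratic extension of $F$ is unramified outside $S_0$ and split at all of $S_1$. Put $S=S_0\cup S_1$.

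\begin{thm}\label{TF}
Let $\tilde f=\prod\tilde f_v$ and $f=\prod f_v$ match at all $v\ne\fp$. Assume that $(\tilde f_v,f_v)$ is
\begin{itemize}
\item[(1)] a cuspidal pair for $v=\fp$;
\item[(2)] a contracting pair of small level for $v\in S_1$;
\item[(3)] the pair of units, or a contracting pair of Iwahori level, for $v\notin S$.
\end{itemize}
Then $\tr\wt R(\tilde f)=\tr R(f)$.
\end{thm}
\begin{proof}
By (2), only regular classes occur on $G$, and only $G$-regular classes on $H$. Consider a stable class $\gamma$ in $G(F)$ with nonzero contribution, and let $T$ be its centralizer. By (1), $T$ is anisotropic at $\fp$, and $\gamma$ is near $1$ there. By Lemma \ref{cancel} there is $y\in\wh T(F)$ with $y^2=b(\gamma)$.

Transport by $y$ defines lifts on the whole adelic stable class. By (T3) these are the rational lifts at rational points. So the pre-stabilization of \cite[\S9]{K86} applies. As $G$ has Tamagawa number one, it writes the contribution as the sum of the $\kappa$-orbital integrals, where $\kappa$ runs over the Galois invariant characters of $X_*(T)$.

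Complex conjugation acts on $X_*(T)$ by $-1$, so these characters form the group $\wh T(F)[2]$. By Lemma \ref{sign}(1), the weight $\kappa$ amounts to replacing $y$ by $y\kappa$. The contribution is therefore
\begin{equation}\label{roots}
\sum_{y^2=b(\gamma)}\ \prod_v\ \int_{\cl(\gamma)(F_v)}\tilde f_v\bigl(\tau(\tilde\gamma,y)\bigr).
\end{equation}

At $\fp$ write $\gamma=\iota(\exp X')$ with $X'$ near $0$. Then $y=b'(\exp X')\kappa_\fp$ with $\kappa_\fp\in\wh T(F_\fp)[2]$. Since $T$ is anisotropic at $\fp$ and $H^1(F_\fp,G)=1$, a nontrivial $\kappa_\fp$ is a nontrivial character on the set $H^1(F_\fp,T)$ of classes in $\cl(\gamma)$. By (1), only $\kappa_\fp=1$ can contribute. So \eqref{roots} has a single nonzero term, and for it the set
\[\mathcal Z=\{\delta\in T':\ (\iota\delta,b'\delta)=(\gamma,y)\}\]
is nonempty, since it contains $\exp X'$.

The kernel of $(\iota,b')$ is killed by $2$, and by \eqref{B} all roots $\alpha'$ are trivial on it. So it is a constant central subgroup $(\Z/2)^r$ of $H^*$, and $\mathcal Z$ is a torsor under it.

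The torsor $\mathcal Z$ is unramified at the places of the units, by Proposition \ref{unit}(2). At the other places outside $S_0$, the torus $T$ is split and $\gamma$ is conjugate into $\iota(t_\mu)J_T$. So $\mathcal Z$ is unramified there too, and it is trivial at $S_1$. By the choice of $S_1$, it is trivial over $F$.

Hence the point $\delta=\exp X'$ is defined over $F$. The lift $\Lambda_\delta(\gamma)$ is the rational one, so \eqref{roots} equals $\prod_v\Phi(\delta,\tilde f_v)$.

Conversely, let $\delta$ be a stable class in $H^*(F)$, near $1$ at $\fp$, for which this product is nonzero. Then $\iota\delta$ meets $G(F_v)$ for all $v$ and is elliptic at $\fp$. So it meets $G(F)$, by \cite[Thm.~6.6]{K86}: the obstruction can be removed by changing the class at $\fp$. The class of $\delta$ is determined by that of $\iota\delta$. We conclude that
\[\tr\wt R(\tilde f)=\sum_{\delta\text{ near }1\text{ at }\fp}\ \prod_v\Phi(\delta,\tilde f_v)=\sum_\delta\prod_v SO(\delta,f_v).\]
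The last sum is $\tr R(f)$. Indeed, in the pre-stabilization for $H$, the stable cuspidal function $f_\fp$ kills all terms with $\kappa\ne1$, and the classes which contribute meet $H(F)$ for the same reason as above.
\end{proof}

\section{Hecke eigensystems}\label{eigen}

\subsection{Leading exponents}
Let $v\notin S_0$. By the \emph{exponents} of an irreducible representation of $H(F_v)$, or of a genuine one of $\wt G(F_v)$, we mean the characters $\chi$ in \eqref{jacquet} at Iwahori level. They lie in one $W$-orbit, which for a spherical representation is its system of Hecke eigenvalues. We call $\chi$ \emph{leading} if $|\chi(\mu)|\ge|\chi(w\mu)|$ for all $w\in W$ and all dominant $\mu$.

\begin{lemma}\label{leading}
{\rm (1)} A spherical representation of either group has a leading exponent.

{\rm (2)} A representation of $H(F_v)$ with a leading exponent is conjugate under $H_\ad(F_v)$ to a spherical one.

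{\rm (3)} A genuine representation with a leading exponent whose stabilizer in $W$ is trivial is spherical.
\end{lemma}
\begin{proof}
These representations are constituents of unramified principal series. Put the inducing character in Langlands position, and induce in stages. The principal series is then induced from an essentially unitary principal series $\bigoplus\omega_i$ of a Levi subgroup, with the $\omega_i$ irreducible.

By the Langlands classification (\cite{BJ} for covers), the constituents with a leading exponent are the Langlands quotients attached to the $\omega_i$. Their sum is the image of the standard intertwining operator. That operator is nonzero on the spherical vector, by the Gindikin--Karpelevich formula (\cite{McN} for covers). This proves (1).

For $H$, the adjoint torus permutes the $\omega_i$ transitively \cite{Keys}, which gives (2). In case (3) the inducing character is regular. Then the unitary principal series has only scalar endomorphisms, so there is a single $\omega_i$.
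\end{proof}

\subsection{Lifts in characteristic zero}

\begin{proof}[Proof of Theorem \ref{classical}]
Choose $S_0$ and $S_1$ as in \S\ref{identity}, with $\wt\pi$ spherical outside $S_0$. At the places of $S_0$ we fix the following pairs.
\begin{itemize}
\item At infinity, take the pair of Proposition \ref{arch} for the weight $\lambda$ of $\wt\pi$.
\item At $\fp$, take the pair of Lemma \ref{positive}.
\item At the other places, let $\tilde f_v$ be the idempotent of a small subgroup of the level, and let $f_v$ be given by Proposition \ref{small}.
\end{itemize}
Let $V$ be any finite set of places outside $S$. At $v\in S_1\cup V$ take contracting pairs with parameters $\mu_v$, of a fixed small level on $S_1$ and of Iwahori level on $V$. Elsewhere take the units.

Both sides of Theorem \ref{TF} are then finite linear combinations of characters of $(\mu_v)$, by \eqref{jacquet}. They agree for all $\mu_v$ far from the walls, so their coefficients agree. On the side of $\wt G$ all contributions are nonnegative, and those of $\wt\pi$ are positive.

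For $v\in V$ choose a leading exponent $\chi_v$ of $\wt\pi_v$. It follows that there is an automorphic representation $\pi_V$ of $H(\A)$ with the following properties. It has weight $\lambda'$, it has the exponent $\chi_v$ at each $v\in V$, it is spherical outside $S\cup V$, and its level at $S$ is independent of $V$.

By Lemma \ref{leading}(2), each $\pi_{V,v}$ with $v\in V$ is spherical for some hyperspecial subgroup. The center $Z$ of $H$ is a product of copies of $\mu_2$. The conjugacy classes of hyperspecial subgroups are indexed by $H^1(F_v,Z)/H^1(\cO_v,Z)$. By our assumption on the narrow class group, some totally positive class in $H^1(F,Z)$ has any prescribed images in these quotients outside $S_0$. By the Hasse principle for $H$, that class comes from $H_\ad(F)$.

After conjugating by $H_\ad(F)$, we may therefore assume that $\pi_V$ is spherical outside $S$. The image of $H(F_v)$ has finite index in $H_\ad(F_v)$, so the level at $S$ can still be chosen independently of $V$. Away from $p$ it depends only on the level of $\wt\pi$ away from $p$.

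Thus the $\pi_V$ lie in a finite set. If each member of that set disagreed with $\wt\pi$ at some place outside $S$, we could put all these places in $V$ and obtain a contradiction.
\end{proof}

\subsection{Main theorem}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Fix $U_p$ and $N$. Choose a lattice $L\subset\fg(F_\fp)$ and a regular elliptic element $X_0$. There is an integer $c$ with the following property: if $X\in\Q_pX_0$ and $Z\mapsto\psi((X,Z))$ has order greater than $p^c$ on $L$, then $(L,X)$ is an elliptic pair. Choose such an $X$ of order $p^{c+N}$, and put
\[\mathcal R=\Z_p[\zeta]\Big/\Bigl(\frac{\zeta^{p^{c+N}}-1}{\zeta^{p^c}-1}\Bigr),\qquad \mathcal R/(\zeta-1)=\Z/p^N .\]
Take $m$ large, and view $\psi_{X,m}$ as a character of $K_m$ with values in $\langle\zeta\rangle\subset\mathcal R^\times$. Let $U'\subset U_pU^p$ be the level obtained by replacing the factor at $\fp$ with $K_m$.

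Let $\mathcal M$ be the module of genuine $\mathcal R$-valued forms on which $U'$ acts through this character. For large $m$ the group $U'$ acts freely on $G(F)\backslash G(\A_f)$. So $\mathcal M$ is free over $\mathcal R$, and
\[\mathcal M/(\zeta-1)\mathcal M=M(\wt G,U',\Z/p^N)\supset M(\wt G,U_pU^p,\Z/p^N).\]

On the other hand, $\mathcal M\otimes_{\Z_p}\overline\Q_p$ is a sum of spaces of automorphic forms of types $\psi_{iX,m}$, for finitely many elliptic pairs $(L,iX)$. Theorem \ref{classical} applies to all of them once $m$ is large. The action of $\cH^S$ on these spaces is semisimple.

So $\mathcal M$ is killed by the annihilator $\mathfrak a$ of one finite dimensional space of forms on $H$. Its tame level $U_H^p$, and the set $S$, depend only on $U^p$. The ideal $\mathfrak a+(p^N)$ is open in the topology defining $\T(H,U_H^p)$, and it kills $M(\wt G,U_pU^p,\Z/p^N)$.

Hence the identity of $\cH^S$ extends continuously. The extension is surjective, since its image is compact and dense. The last assertion follows by taking open maximal ideals.
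\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $\theta$ be the given eigensystem. Choose $S$ as in \S\ref{identity}, with $S_0$ containing the Iwahori places. Fix small groups $J_v$ at the finite places of $S\setminus\{\fp\}$. With the hyperspecial groups elsewhere, they define a tame level $U^p$ for $\wt G$.

Suppose that $\theta$ is none of the finitely many genuine eigensystems (mod $p$) of this tame level. Then there is a finite set $V$, disjoint from $S$, on which it differs from each of them.

Let $\lambda'=\iota^*\rho-\rho'$, and fix an elliptic pair $(L,X)$ for $H$. Let $\mathcal M_m$ be the space of forms on $H$ of weight $\lambda'$, tame level $U_H^p$ and type $\psi_{X,m}$. For large $m$, its natural lattice reduces to a sum of copies of $M(H,K_mU_H^p,\Fp)$. The latter is free over the local ring $\Fp[K_{m_1}/K_m]$, for a fixed large $m_1$. So is its direct summand belonging to $\theta$. Hence the eigenforms lifting $\theta$ make up a positive proportion of $\mathcal M_m$, independent of $m$.

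Let $\phi$ be a spherical Hecke operator at $V$. For large $m$ only the identity contributes to its trace on $\mathcal M_m$, which is then $\phi(1)\dim\mathcal M_m$. So the Satake parameters at $V$ become equidistributed for the Plancherel measure. The parameters with a nontrivial stabilizer in $W$ at some $v\in V$ form a closed set of measure zero. Therefore, for large $m$, some $\pi$ occurring in $\mathcal M_m$ lifts $\theta$ and has trivial stabilizers at $V$.

Now apply Theorem \ref{TF} to the following pairs: that of Proposition \ref{arch} with $\lambda=0$; that of Lemma \ref{positive} for $H$ at $\fp$; contracting pairs of level $J_v$ at the other finite places of $S$; contracting pairs of Iwahori level at $V$; and the units elsewhere.

On the side of $H$ all contributions are nonnegative, after a normalization at infinity. Those of $\pi$ are positive, since $\pi_v$ has unramified exponents at every finite $v\ne\fp$. So there is a genuine automorphic representation $\wt\pi$ of trivial weight which has level $U^p$ outside $V\cup\{\fp\}$, and which shares a leading exponent with $\pi$ at each $v\in V$.

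By Lemma \ref{leading}(3), $\wt\pi$ is spherical at $V$. Its reduction has tame level $U^p$ and agrees with $\theta$ on $V$. This is a contradiction.
\end{proof}

\section{Spin groups and Siegel modular forms (mod $p$)}

Take $F=\Q$, $p>2$ and $g\ge2$. Let $G$ be the spin group of any positive definite quadratic space of dimension $2g+1$.

\begin{cor}\label{siegel}
Let $\theta$ be a system of Hecke eigenvalues appearing in genuine algebraic modular forms {\rm (mod $p$)} on $\wt G$. Then there is a vector valued Siegel eigenform {\rm (mod $p$)}, of genus $g$ and level prime to $p$, on which the Hecke algebra of $\mathrm{Sp}_{2g}$ acts by $\theta$ at almost all primes.
\end{cor}
\begin{proof}
Let $D$ be the quaternion algebra ramified at $p$ and $\infty$. Let $I=\mathrm{GU}_g(D)$ be the group attached to a superspecial point of the Siegel variety. We may take for $H$ the kernel of the similitude character of $I$.

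Let $U_p\subset I(\Q_p)$ be the open pro-$p$ subgroup used in \cite{TY}. By Theorem \ref{main}, the system $\theta$ appears on $H$ at level $U\cap H(\A_f)$, for some small $U=U_pU^p\subset I(\A_f)$.

A positive rational number which is a unit at every prime equals $1$. So the double coset space of $H$ at this level injects into that of $I$. Restriction of functions is therefore surjective, and it commutes with the Hecke operators of $H$. Hence $\theta$ extends to an eigensystem of algebraic modular forms (mod $p$) on $I$ of level $U$.

By \cite[Thm.~0.1]{TY} (see also \cite{Ghitza}), the eigensystems on $I$ of this level are exactly those in the global sections of the automorphic bundles on the Siegel variety over $\Fp$ of level $U^p$.
\end{proof}

\begin{remark}
Theorem \ref{main} reduces the existence of Galois representations for $\cH^S$-eigensystems (mod $p$) on $\wt G$ to Gross's conjecture for the linear group $H$. Any Galois representation attached to the eigensystems of $H$ is thereby attached to those of $\wt G$. We do not prove that conjecture for any new linear group.
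\end{remark}

\end{document}
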